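\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\oA}{\mathring{A}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
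\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Complexity of cyclotomic quiver Hecke algebras]
{Complexity of cyclotomic quiver Hecke algebras \\ of finite Cartan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity of the cyclotomic quiver Hecke algebras over $\C$ for all finite Cartan types and all highest weights. It is the dimension of an explicit subvariety of an affine Springer fiber, twisted by a diagram automorphism in the non-simply laced types.
\end{abstract}

\maketitle

\section*{Introduction}

The {\it cyclotomic quiver Hecke algebras} $R^\Lambda(\beta)$ of Khovanov--Lauda \cite{KL09,KL11} and Rouquier \cite{R08} categorify the weight spaces of the highest weight module $V(\Lambda)$ \cite{KK12}. A basic problem is to read off from $\Lambda$ and $\beta$ how complicated their module categories are. Erdmann and Nakano \cite{EN02} found the representation type of the blocks of Hecke algebras of symmetric groups. Ariki and Park carried this over to other affine types at level one, and met a new pattern in type $C_\ell^{(1)}$ \cite{AP16}. Higher levels in affine types $A$ and $C$ are treated in \cite{ASW23,AHSW}.

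Almost all of these algebras are wild, so the representation type does not distinguish among them. The finer invariant behind the argument of \cite{EN02} is the {\it complexity}, the rate of growth of minimal projective resolutions. For a group algebra it is the $p$-rank of the group, by Quillen's theorem. It has been studied for Iwahori--Hecke algebras of classical type \cite{BEM10,Lin11,NX19}, but I know of no published formula for general $\Lambda$ in any type of rank at least two.

In this paper, we compute the complexity of $R^\Lambda(\beta)$ over $\C$ for every finite Cartan type and all $\Lambda$ and $\beta$ (Theorem \ref{Thm: main}). To state the answer in the simply laced types, put $e_\Lambda=\sum_i t^{\langle h_i,\Lambda\rangle}e_i\in\g[t]$ and
$$
\cN^\Lambda=\{u\in N^-(\C[t^{-1}]) \mid u(\infty)=1,\ \Ad(u)e_\Lambda\in\g[t]\}.
$$
This is the intersection of a semi-infinite orbit with the affine Springer fiber of a regular nilpotent element. For $\beta=\sum k_i\alpha_i$, let $\cN^\Lambda_{\le\beta}$ consist of those $u$ for which $uv_i$ has a pole of order at most $k_i$ for all $i$, where $v_i$ is the highest weight vector of the $i$th fundamental module. We may assume that $\Lambda-\beta$ is dominant, and then
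$$
\cx R^\Lambda(\beta)=\dim\cN^\Lambda_{\le\beta}.
$$
In types $B$, $C$, $F$ and $G$, the same formula holds with twisted loops in a simply laced group.

Some consequences are collected in Corollary \ref{Cor: main}. For instance, if $\omega$ is a minuscule weight in a simply laced type, the largest complexity for $\Lambda=k\omega$ is the dimension of the space of $(k-1)$-jets of $\Spec H^*(G/P_\omega)$. The theorem also applies in affine types when $\beta$ is supported on a Dynkin subdiagram. Thus the maximal weights of level one in type $C_\ell^{(1)}$, whose several Weyl group orbits are a special feature of \cite{AP16}, give algebras of complexity $0,1,\dots,\lfloor \ell/2\rfloor$. We do not treat general $\beta$ in affine types, or fields of positive characteristic.

The proof has three steps. We first enlarge the quiver Hecke algebra $R(\beta)$ to an algebra $A(\beta)$ by letting strands go round a cylinder in one direction. It is the positive part of the cylindrical quiver Hecke algebra of \cite{Web22,ADLSZ}. We show that the cylindrical algebra is an Azumaya algebra over a space of twisted based maps to a flag variety (Proposition \ref{Prop: Azumaya}), and classify the irreducible $A(\beta)$-modules (Proposition \ref{Prop: simples}). In the simply laced types, the description of the center is a form of a theorem of Braverman, Finkelberg and Nakajima \cite{BFN19}, and we borrow their method of checking it in codimension one. Twisted based maps were studied in \cite{BF17}.

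Next, $\Lambda$ defines a central element $W$ of $A(\beta)$, and the derived category of $R^\Lambda(\beta)$ is described by matrix factorizations of $W$ (Theorem \ref{Thm: MF}). The model is the theory of complete intersections \cite{Eis80,AB00}. The dg algebra which appears here plays the role of the one used by Naisse and Vaz \cite{NV22} to resolve $R^\Lambda(\beta)$.

Finally, we compute the supports of matrix factorizations. As a function on based maps, $W$ is the Whittaker term of the Gaiotto--Witten superpotential \cite{BDF16}, and its critical points are the points of $\cN^\Lambda$ (Proposition \ref{Prop: critical}). They are local analogues of the nilpotent Higgs fields in an upward flow considered in \cite{HH22,Gon25}.

\section{Loop groups}\label{Sec: loops}

Let $(a_{ij})_{i,j\in I}$ be an indecomposable Cartan matrix of finite type, with simple roots $\alpha_i$ and simple coroots $h_i$, so that $a_{ij}=\langle h_i,\alpha_j\rangle$. Let $\mathsf Q^+=\sum\Z_{\ge0}\alpha_i$, and write $|\gamma|$ for the height of $\gamma\in\mathsf Q^+$. Put $\sd_i=(\alpha_i|\alpha_i)/2$, normalized so that $\min\sd_i=1$, and $m=\max\sd_i\in\{1,2,3\}$. We fix a dominant integral weight $\Lambda$ and a primitive $m$th root of unity $\zeta$.

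Let $G$ be the simply connected complex group of the given type if $m=1$. In types $B_\ell$, $C_\ell$, $F_4$, $G_2$, let it be of type $D_{\ell+1}$, $A_{2\ell-1}$, $E_6$, $D_4$ respectively. We use the usual notation $B$, $N$, $N^-$, $\g$, $\bo^-$, $\n$, $\n^-$, $\Delta_+$ for $G$. For a vertex $j$ of its Dynkin diagram, we have Chevalley generators $e_j,f_j$, a simple coroot $\check\alpha_j$, and a highest weight vector $v_j$ of the $j$th fundamental module.

Let $\sigma$ be a diagram automorphism of $G$ of order $m$. We regard $I$ as a connected set of representatives for its orbits on the vertices. The orbit of $i$ has $m/\sd_i$ elements. If $m>1$, deleting the fixed vertices leaves $m$ components, which $\sigma$ permutes. For $\gamma=\sum k_i\alpha_i$, put
$$
\tilde\gamma=\sum_{i\in I}k_i\sum_{r=0}^{m-1}\check\alpha_{\sigma^r(i)} .
$$
Then $|\tilde\gamma|=m|\gamma|$ and $[\tilde\gamma,e_i]=\sd_i\langle h_i,\gamma\rangle e_i$.

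A {\it based loop} is an element $u\in N^-(\C(t))$ with $u(\infty)=1$. Let $q_j$ be the monic least common denominator of $uv_j$, and $r_j$ the coefficient of $f_j$ in $\log u$. The {\it degree} of $u$ is $\theta=\sum(\deg q_j)\check\alpha_j$. Its local degree $\theta_c$ at $c\in\C$ is defined in the same way from the multiplicities of the root $c$. By the Iwasawa decomposition,
\begin{equation}\label{Eq: Iwasawa}
u=g\,(t-c)^{-\theta_c}u',\qquad g\in G(\C[[t-c]]),\quad u'\in N(\C(\!(t-c)\!)).
\end{equation}
Through $u\mapsto uB$, based loops of degree $\theta$ are the based maps $\mathbb P^1\to G/B$ of degree $\theta$. They form the open zastava space $\widetilde\cM(\theta)$. We use the following known facts, for which see \cite[Sec.\ 1--3]{BDF16} and \cite[Sec.\ 2(i)]{BFN19}.
\begin{itemize}
\item[(Z1)] $\widetilde\cM(\theta)$ is a smooth affine variety of dimension $2|\theta|$.
\item[(Z2)] Over the space of decompositions of the colored divisor $(q_j)_j$ into disjoint divisors of degrees $\theta'$ and $\theta''$, it is canonically isomorphic to $\widetilde\cM(\theta')\times\widetilde\cM(\theta'')$, and $r_j=r_j'+r_j''$.
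\item[(Z3)] If no two vertices in the support of $\theta$ are adjacent, it is the variety of tuples of rational functions $r_j$ which vanish at $\infty$ and have exact denominators $q_j$. If $\theta=\check\alpha_j+\check\alpha_{j'}$ with $j,j'$ adjacent, write $r_j=\eta/(t-w)$ and $r_{j'}=\eta'/(t-w')$. Then its coordinate ring is generated by $w,w',\eta,\eta'$ and $(\eta\eta'/(w-w'))^{\pm1}$.
\end{itemize}
The tangent space at $u$ is $H^0(\mathbb P^1,\cV(-\infty))$, where $\cV$ is the pullback of the tangent bundle of $G/B$, and the corresponding $H^1$ vanishes. A variation $u\xi$ of $u$, with $\xi\in\n^-(\C(t))$, corresponds to the rational section $\Ad(u)\xi$ of $\cV$.

A based loop is {\it twisted} if $u(\zeta t)=\sigma(u(t))$. Let $\cM(\gamma)$ be the variety of twisted loops in $\widetilde\cM(\tilde\gamma)$. It is the fixed locus of an action of $\Z/m$, so it is smooth and affine.

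\begin{lemma}\label{Lem: twisted}
\begin{enumerate}
\item For a twisted loop, $q_i$ is a polynomial in $t^{\sd_i}$ for $i\in I$. In particular, $\theta$ and $\theta_0$ are of the form $\tilde\gamma$.
\item $\cM(\gamma)$ has pure dimension $2|\gamma|$.
\item The fibers of the map $u\mapsto(q_i)_{i\in I}$ on $\cM(\gamma)$ have dimension at most $|\gamma|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The polynomial $q_{\sigma(j)}(\zeta t)$ is proportional to $q_j(t)$. So it suffices to show, for a fixed vertex $i$, that $m$ divides the order $k$ of the pole of $uv_i$ at $0$. Let $\sigma$ act on the $i$th fundamental module, fixing $v_i$. The leading coefficient $v$ of $uv_i$ satisfies $\sigma v=\zeta^{-k}v$. The value of the based map at $0$ lies in $(G/B)^\sigma=G^\sigma/B^\sigma$, so $v$ is proportional to a vector in $G^\sigma v_i$. Hence $\sigma v=v$.

(2) Filter $\cV$ by the heights of roots. By \eqref{Eq: Iwasawa}, the associated graded bundle is a sum of line bundles indexed by $\alpha\in\Delta_+$. Their sections are the $\xi f_\alpha$ such that $\xi$ has a pole of order at most $\alpha(\theta_c)$ at each $c$. Compare with the trivial bundle, whose twist by $-\infty$ has no cohomology. We find that the tangent space, as a virtual representation of $\Z/m$, is a signed sum over pairs $(c,\alpha)$ of spaces spanned by $|\alpha(\theta_c)|$ consecutive powers of $t-c$, multiplied by $f_\alpha$. Only pairs with $c=0$ and $\sigma\alpha=\alpha$ contribute to the trace of a nontrivial element. For these, $m$ divides $\alpha(\theta_0)$ by (1), so the trace is zero. Thus the invariants have dimension $2|\tilde\gamma|/m$.

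(3) Let $F$ be the fiber over $(q_j)$, with $\gamma\ne0$. The twisted loops for which all $q_juv_j$ are polynomial form an affine variety $\overline F$. It contains $F$ as an affine open subset, and the complement is a finite union of fibers of degrees $\gamma'<\gamma$. Conjugation by a $\sigma$-invariant regular antidominant cocharacter preserves $F$ and contracts $\overline F$ to $u=1$. So no component of $F$ is closed in $\overline F$. The complement of a dense affine open subset has pure codimension one, and the assertion follows by induction on $|\gamma|$.
\end{proof}

Put $\lambda_i=\sd_i(\langle h_i,\Lambda\rangle+1)-1$ and
$$
e_\Lambda=\sum_{i\in I}\sum_{r=0}^{m-1}\zeta^{-r(\lambda_i+1)}\,t^{\lambda_i}e_{\sigma^r(i)} .
$$
It satisfies $\sigma(e_\Lambda(t))=\zeta e_\Lambda(\zeta t)$. We define
$$
\cN^\Lambda_\gamma=\{u\in\cM(\gamma)\mid \Ad(u)e_\Lambda\in\g[t]\},\qquad
\cN^\Lambda_{\le\beta}=\bigcup_{\gamma\le\beta}\cN^\Lambda_\gamma,\qquad
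\cN^\Lambda=\bigcup_{\gamma}\cN^\Lambda_\gamma .
$$
Write $e_\Lambda=\Ad(h)e$, where $e=\sum_je_j$ and $h$ is a $\C[t^{\pm1}]$-point of the adjoint torus.

\begin{lemma}\label{Lem: N}
If $u\in\cN^\Lambda_\gamma$, then $h^{-1}uh\in N^-(\C[t])$ and $\Lambda-\gamma$ is dominant.
\end{lemma}
\begin{proof}
Put $v=h^{-1}uh$. Since $\Ad(u)e_\Lambda\in e_\Lambda+\bo^-[t]$ and $\Ad(h^{-1})$ preserves $\bo^-[t]$, the element $\Ad(v)e$ is polynomial. Let $\xi_k$ be the component of $\log v$ of height $-k$. If $\xi_1,\dots,\xi_{k-1}$ are polynomial, so is $[\xi_k,e]$. Then so is $\xi_k$, because $\ad e$ is injective on $\n^-$.

In particular, $\theta_0=\tilde\gamma$. By \eqref{Eq: Iwasawa}, $\Ad(t^{-\tilde\gamma}u')e_\Lambda$ is regular at $0$. Its coefficient of $e_i$ gives $\lambda_i\ge\sd_i\langle h_i,\gamma\rangle$, that is, $\langle h_i,\Lambda-\gamma\rangle\ge0$.
\end{proof}

Thus the points of $\cN^\Lambda$ have poles only at $0$, of bounded order. So $\cN^\Lambda$ is an affine variety, and $\cN^\Lambda_{\le\beta}$ is closed in it. Let $\Res$ denote the sum of the residues at all finite points, and define a function on $\cM(\gamma)$ by
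\begin{equation}\label{Eq: W geometric}
W(u)=\sum_{i\in I}\Res\, t^{\lambda_i}r_i\,dt .
\end{equation}

\begin{prop}\label{Prop: critical}
The set of critical points of $W$ on $\cM(\gamma)$ is $\cN^\Lambda_\gamma$.
\end{prop}
\begin{proof}
Take the invariant form on $\g$ with $(e_j,f_j)=1$. The function $\widetilde W=\Res\,(e_\Lambda,\log u)\,dt$ on $\widetilde\cM(\tilde\gamma)$ is invariant under $\Z/m$ and restricts to $mW$. So a twisted loop is critical for $W$ if and only if it is critical for $\widetilde W$.

The dual $\cV^*$ is the subbundle of the trivial bundle $\g$ with generic fiber $\Ad(u)\n$. It has the rational section $\Phi=\Ad(u)e_\Lambda$, and
$$
d\widetilde W(u\xi)=\Res\,(e_\Lambda,\xi)\,dt=\Res\,(\Phi,\Ad(u)\xi)\,dt .
$$
If $\Phi$ is polynomial, this vanishes on the tangent space. Conversely, suppose that it vanishes there. By Serre duality, there is a rational section $\Phi'$ of $\cV^*$ which vanishes at $\infty$ and for which $\Phi-\Phi'$ is polynomial. Modulo $\bo^-$ we have $\Phi\equiv e_\Lambda$. So the image of $\Phi'$ in $\g/\bo^-$ is a polynomial vanishing at $\infty$, hence zero. Thus $\Phi'\in\bo^-\cap\Ad(u)\n=0$ over $\C(t)$, and $\Phi$ is polynomial.
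\end{proof}

We close the section with some computations of $\cN^\Lambda$.

\begin{prop}\label{Prop: examples}
\begin{enumerate}
\item $\dim\cN^\Lambda_{\le\beta}$ is at most the largest $c$ for which there is a chain of dominant weights $\Lambda=\mu_0>\dots>\mu_c\ge\Lambda-\beta$.
\item If $m=1$, then $\dim\cN^\Lambda\le|\Delta_+|\max_i\langle h_i,\Lambda\rangle$. Moreover, for integers $0\le s\le k$,
$$\dim\cN^{k\rho}\ge\sum_{\alpha\in\Delta_+}\min(s\hgt\alpha,\,k-s),$$
where $\rho$ is the sum of the fundamental weights.
\item Let $m=1$, $k\ge1$, and let $\omega$ be a minuscule weight with parabolic subgroup $P_\omega$. Then $\cN^{k\omega}$ is the variety of algebra homomorphisms $H^*(G/P_\omega,\C)\to\C[t]/(t^k)$.
\item In type $C_\ell$, let $\omega$ be the fundamental weight of the long simple root. Then $\cN^{k\omega}$ is the variety of monic polynomials $f(z,t)$ of degree $\ell$ in $z$ over $\C[t]/(t^{2k+1})$ such that $f(z,t)f(z,-t)=z^{2\ell}$. For $k=1$, it has dimension $\lfloor\ell/2\rfloor$.
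\end{enumerate}
\end{prop}
\begin{proof}
(1) Apply the argument of Lemma \ref{Lem: twisted}(3) to the affine open subset $\cN^\Lambda_\gamma$ of $\cN^\Lambda_{\le\gamma}$, and use Lemma \ref{Lem: N}.

(2) The same contraction shows that every component of $\cN^\Lambda$ contains $1$. The tangent space at $1$ lies in $\{\xi\in t^{-1}\n^-[t^{-1}]\mid[\xi,e_\Lambda]\in\g[t]\}$. The dimension of this space is the least order of vanishing at $0$ of a maximal minor of $\ad e_\Lambda:\n^-\to\bo^-$, which gives the upper bound.

For the lower bound, let the coefficient of $f_\alpha$ in $\log u$ range over the elements of $t^{-1}\C[t^{-1}]$ with a pole of order at most $s\hgt\alpha$. The component of $\Ad(u)t^ke$ of height $-d$ has a pole of order at most $s(d+1)-k$. So $\cN^{k\rho}$ is cut out of this affine space by $\sum_\alpha\max(0,s\hgt\alpha+s-k)$ equations, and it contains $1$.

(3) By Lemma \ref{Lem: N}, the map $u\mapsto v=h^{-1}uh$ identifies $\cN^{k\omega}$ with the set of $\C[t]/(t^k)$-points $v$ of the unipotent radical opposite to $P_\omega$ such that $\Ad(v)e\in\operatorname{Lie}P_\omega$. These are the $\C[t]/(t^k)$-points $v^{-1}P_\omega$ of the zero scheme of the vector field $e$ on $G/P_\omega$. That scheme is $\Spec H^*(G/P_\omega,\C)$ by \cite{AC87}.

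(4) Here $G=SL_{2\ell}$, the exponent $\lambda_i$ is $2k+1$ at the middle vertex, and the others are zero. Let $e$ act on $\C[z]/(z^{2\ell})$ as multiplication by $z$. If we forget the twisting condition, the proof of (3) identifies our loops with the $e$-stable summands $L(t)$ of rank $\ell$ over $\C[t]/(t^{2k+1})$. These are the ideals $(f)$, where $f$ is a monic divisor of $z^{2\ell}$ of degree $\ell$.

The automorphism $\sigma$ sends $L$ to its orthogonal complement for the form given by the coefficient of $z^{2\ell-1}$ in $a(z)b(-z)$. Also $\sigma(h(t))=\epsilon h(-t)$, where $\epsilon$ is the substitution $z\mapsto-z$. So the loop is twisted if and only if $L(-t)=\epsilon L(t)^\perp=(z^{2\ell}/f)$. For $k=1$, write $f=z^\ell+at+bt^2$ with $a,b\in\C[z]$ of degree less than $\ell$. The equation becomes $2z^\ell b=a^2$, and $a$ is any multiple of $z^{\lceil\ell/2\rceil}$.
\end{proof}

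\section{Quiver Hecke algebras}\label{Sec: KLR}

Orient the Dynkin diagram on $I$, and put
$$
g_{ij}(u,v)=\begin{cases}(v-u)^{-1}&\text{if } i=j,\\ u^{-a_{ij}}-v^{-a_{ji}}&\text{if } i\to j,\\ 1&\text{otherwise.}\end{cases}
$$
Let $P=\bigoplus_{\nu\in I^n}\C[x_1,\dots,x_n]e(\nu)$, where the $e(\nu)$ are orthogonal idempotents. Let $K$ be its total ring of fractions and $S=P^{\Sy_n}$. For positions $k\ne l$, we write
$$
g_{kl}=\sum_\nu g_{\nu_k\nu_l}(x_k,x_l)e(\nu),\qquad
\delta_{kl}=\sum_{\nu_k=\nu_l}e(\nu),\qquad
x_k^\Lambda=\sum_\nu x_k^{\langle h_{\nu_k},\Lambda\rangle}e(\nu).
$$
The {\it quiver Hecke algebra} $R(n)$ is the subalgebra of $K\rtimes\Sy_n$ generated by $P$ and
$$
\psi_k=(s_k+\delta_{k,k+1})g_{k,k+1}\qquad(1\le k<n).
$$
By \cite[Prop.\ 3.12]{R08}, this agrees with the usual definition by generators and relations for $\mathcal Q_{ij}(u,v)=g_{ij}(u,v)g_{ji}(v,u)$. As the diagram is a tree, other choices of $\mathcal Q_{ij}$ differ by rescaling the generators. The elements $\psi_k^2$, the elements $\psi_kf-s_k(f)\psi_k$ for $f\in P$, and the differences of the two sides of the braid relations all lie in $P$. Products $\psi_w$ along chosen reduced words form a $P$-basis of $R(n)$.

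Put $R^\Lambda(n)=R(n)/(x_1^\Lambda)$. For $|\beta|=n$, let $e(\beta)$ be the sum of the $e(\nu)$ with $\sum\alpha_{\nu_k}=\beta$. It cuts out the algebras $R(\beta)$ and $R^\Lambda(\beta)$. When $\beta$ is fixed, we also write $P$, $K$, $S$ for the parts cut out by $e(\beta)$. Then $S$ is a polynomial ring in $n$ variables, and $R(\beta)$ is free of finite rank over it. We need three known results.
\begin{itemize}
\item[(R1)] $R(\beta)$ has finite global dimension. This is \cite[Thm.\ 4.7]{McN15} for graded modules, and the ungraded statement follows by \cite[Thm.\ II.8.2]{NvO82}.
\item[(R2)] $R^\Lambda(\beta)$ is finite dimensional. The restriction functor $E_i$ is exact and preserves projectives. If $\langle h_i,\Lambda-\beta\rangle\ge1$, every $R^\Lambda(\beta)$-module $M$ is a direct summand of $E_iF_iM$, where $F_i$ is induction \cite[Sec.\ 4, Thm.\ 5.2]{KK12}.
\item[(R3)] If $\Lambda-\beta$ and $\Lambda-\beta'$ are conjugate under the Weyl group, then $R^\Lambda(\beta)$ and $R^\Lambda(\beta')$ are derived equivalent \cite[Thm.\ 6.4]{CR08}.
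\end{itemize}

The {\it complexity} $\cx H$ of a finite dimensional algebra $H$ is the least integer $c\ge0$ such that, for every finite dimensional module, the $j$th term of its minimal projective resolution has dimension $O(j^{c-1})$. Equivalently, $\dim\Hom(X,X[j])=O(j^{c-1})$ for all $X\in D^b(H\text{-mod})$. Hence it is a derived invariant.

\begin{lemma}\label{Lem: monotone}
If $\Lambda-\beta$ is dominant and $\gamma\le\beta$, then $\cx R^\Lambda(\gamma)\le\cx R^\Lambda(\beta)$.
\end{lemma}
\begin{proof}
Let $\gamma\neq\beta$. As $(\beta-\gamma|\beta-\gamma)>0$, some $i$ satisfies $\gamma+\alpha_i\le\beta$ and $\langle h_i,\beta-\gamma\rangle\ge1$. Then $\langle h_i,\Lambda-\gamma\rangle\ge1$. Applying $E_i$ to a projective resolution of $F_iM$ and using (R2), we obtain $\cx R^\Lambda(\gamma)\le\cx R^\Lambda(\gamma+\alpha_i)$. Now repeat.
\end{proof}

Let $\widetilde\Sy_n$ be the group of bijections $w$ of $\Z$ with $w(k+n)=w(k)+n$. It contains $\pi:k\mapsto k+1$ and the elements
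\begin{equation}\label{Eq: y}
y_k=s_{k-1}\cdots s_1\pi s_{n-1}\cdots s_k ,
\end{equation}
which add $n$ to the class of $k$ and fix the other classes. It acts on $K$ through $\Sy_n$. Put
$$
\cK=K\rtimes\widetilde\Sy_n=K[y_1^{\pm1},\dots,y_n^{\pm1}]\rtimes\Sy_n,\qquad
\cK^+=K[y_1,\dots,y_n]\rtimes\Sy_n .
$$
Let $A(n)\subset\cK^+$ be the subalgebra generated by $R(n)$ and $\pi$. The {\it cylindrical algebra} $\oA(n)$ is obtained from it by inverting the central element $\pi^n=y_1\cdots y_n$. We define $A(\beta)$ and $\oA(\beta)$ using $e(\beta)$, and put $A(0)=\oA(0)=\C$. The degree in the $y_k$ is called the {\it winding degree}. It gives a grading $A(n)=\bigoplus_{d\ge0}A_d$ with $A_0=R(n)$.

There is an anti-automorphism of $\cK$ which reverses the positions in $K$, fixes $\pi$ and sends $s_k$ to $-s_{n-k}$. It sends $\psi_k$ to $-\psi_{n-k}$, so it preserves $R(n)$ and $A(n)$.

\begin{lemma}\label{Lem: basis}
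The products $\psi_w$, for $w\in\widetilde\Sy_n$, form a $P$-basis of $\oA(n)$ and a $K$-basis of $\cK$. We have $A(n)=\oA(n)\cap\cK^+$.
\end{lemma}
\begin{proof}
Here reduced words may involve $\pi^{\pm1}$, which have length zero. Conjugation by $\pi$ cyclically permutes the elements $\psi_k$, $k\in\Z/n$. So the relations recalled above hold for all of them, and the $\psi_w$ span $\oA(n)$. They form a $K$-basis of $\cK$ because $\psi_w\in K^\times w+\sum_{v<w}Kv$.

The algebra $\cK^+$ is spanned by those $w$ which preserve $\Z_{>0}$. If such a $w\neq1$ satisfies $w(1)<\dots<w(n)$, then $w(n)>n$, and $w\pi^{-1}$ also preserves $\Z_{>0}$. Hence each such $w$ has a reduced word in $s_1,\dots,s_{n-1},\pi$. The corresponding $\psi_w$ lie in $A(n)$. They form a $K$-basis of $\cK^+$, by counting in each winding degree. This proves the last assertion.
\end{proof}

We consider the following central elements of $\cK^+$, where $\eta_k=y_k\prod_{l\ne k}g_{kl}$ and $T$ runs over subsets of $\{1,\dots,n\}$:
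\begin{equation}\label{Eq: central}
W=\sum_{k=1}^nx_k^\Lambda\eta_k,\qquad
z_r=\sum_{|T|=r}\ \prod_{k\in T}\Bigl(y_k\prod_{l\notin T}g_{kl}\Bigr)\quad(r\ge1).
\end{equation}
Note that $z_n=\pi^n$, and $z_r=0$ for $r>n$.

\begin{lemma}\label{Lem: W}
We have $W=\sum_{k=1}^n\psi_{k-1}\cdots\psi_1\,x_1^\Lambda\pi\,\psi_{n-1}\cdots\psi_k$. In particular, $W\in A(n)$.
\end{lemma}
\begin{proof}
In the $k$th summand, the $k$th strand goes round the cylinder and crosses each other strand once. Expand each $\psi$ as $sg+\delta g$. Choosing $sg$ everywhere gives $x_k^\Lambda\eta_k$.

Any other term determines a set $T=\{t_1<\dots<t_r\}$ with $r\ge2$, consisting of $k$ and the strands at which $\delta g$ is chosen. Its group element sends $t_1\mapsto t_2\mapsto\cdots\mapsto t_r\mapsto t_1+n$ and fixes the other classes. Its coefficient, written on the right, vanishes unless $\nu$ is constant on $T$. In that case, if $k=t_b$, it is a factor depending only on $T$ times $\prod_{a\ne b}(x_{t_a}-x_{t_{a-1}})^{-1}$, where $t_0=t_r$. The sum over $b$ is zero because $\sum_b(x_{t_b}-x_{t_{b-1}})=0$.
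\end{proof}

\section{Representations of $A(\beta)$}\label{Sec: A}

Let $|\beta|=n$. By Lemma \ref{Lem: twisted}(1), there is a morphism $\cM(\beta)\to\Spec S$ defined by $q_i=\prod_{\nu_k=i}(t^{\sd_i}-x_k)$. Every component dominates $\Spec S$, by parts (2) and (3) of that lemma. For generic $x$, we may write
$$
r_i=\sum_{\nu_k=i}\frac{\eta_k}{t^{\sd_i}-x_k},
$$
and (Z2), (Z3) give $K\otimes_S\C[\cM(\beta)]=K[\eta_1^{\pm1},\dots,\eta_n^{\pm1}]$. We identify these $\eta_k$ with those in \eqref{Eq: central}. Then $\C[\cM(\beta)]$ becomes a subring of the center $K[y_1^{\pm1},\dots,y_n^{\pm1}]^{\Sy_n}$ of $\cK$, with the same field of fractions. The two definitions \eqref{Eq: W geometric} and \eqref{Eq: central} of $W$ agree.

\begin{lemma}\label{Lem: codim one}
\begin{enumerate}
\item We have $S[z_1,\dots,z_n,z_n^{-1}]\subset\C[\cM(\beta)]\subset\oA(\beta)$. In particular, $z_r\in A(\beta)$.
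\item Outside a closed subset of $\Spec S$ of codimension at least two, every nonzero $\oA(\beta)$-module killed by a maximal ideal of $S$ has dimension at least $n!$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\hat x_k=x_k^{m/\sd_{\nu_k}}$. Call a closed point of $\Spec P$ {\it good} if at most one of the equations $\hat x_k=0$ and $\hat x_k=\hat x_l$ $(k<l)$ holds there. The other points form an $\Sy_n$-stable closed set of codimension at least two. Call $k,l$ {\it linked} at a point if $g_{kl}$ or $g_{lk}$ has a zero or a pole there. At a good point there is at most one linked pair, and we may permute the positions so that it is $\{1,2\}$.

Let $\hat P$ be the completed local ring at such a point. Let $\mathcal B$ be the $\hat P$-algebra generated by the $y_k^{\pm1}$ for $k$ outside the linked pair and, if there is a linked pair, by
\begin{itemize}
\item[(a)] $g_{12}y_1$, $g_{21}y_2$ and $(y_1y_2)^{\pm1}$, if $\nu_1\ne\nu_2$,
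\item[(b)] $y_1^{\pm1}$, $y_2^{\pm1}$ and $g_{12}(y_1-y_2)$, if $\nu_1=\nu_2$.
\end{itemize}

We claim that $\hat P\otimes_S\C[\cM(\beta)]=\mathcal B$. Group the roots of the $q_j$ into clusters according to their values at the point, and apply (Z2), which is compatible with $\Z/m$. A cluster at $0$ comes from a single $x_k$. By (Z3), it contributes $\eta_k^{\pm1}$. The other clusters are permuted freely, so each orbit contributes the untwisted space of one cluster. Such a cluster has at most two roots, and two roots have equal or adjacent colors exactly when they come from the linked pair.

For adjacent colors, (Z3) gives the generators (a) up to units, since $g_{12}g_{21}$ is a unit times the difference of the roots. For equal colors, it gives $Y_1^{\pm1}$, $Y_2^{\pm1}$ and $g_{12}(Y_1-Y_2)$, where $Y_1,Y_2$ are the values at the two roots of the numerator of the principal part of $r_j$. These are $y_1,y_2$ multiplied by units which agree along $x_1=x_2$. This proves the claim.

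The elements $z_r$ and $z_n^{-1}$ lie in $\mathcal B$. This is clear term by term, except in case (b), where we pair each $T$ with $s_1T$. So they are regular on $\cM(\beta)$ over the good points. By Lemma \ref{Lem: twisted}, the complement has codimension at least two, and the first inclusion follows.

Let $\hat S$ be the completion of $S$ at the image of our point, and $\hat A=\hat S\otimes_S\oA(\beta)$. The points in its $\Sy_n$-orbit give orthogonal idempotents of $\hat A$ with sum $1$. Let $\varepsilon$ be the one belonging to our point. If $k,k+1$ are not linked at the point with idempotent $\varepsilon'$, then $s_k\varepsilon'\in\hat A$. Such transpositions and $\pi^{\pm1}$ connect any two points of the orbit, since a rotation reverses the order of the linked pair. Hence each $\varepsilon'$ equals $w\varepsilon w^{-1}$ for some $w\in\widetilde\Sy_n$ with $w\varepsilon,\,\varepsilon w^{-1}\in\hat A$.

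Next, $\mathcal B\varepsilon\subset\hat A$. Indeed, \eqref{Eq: y} gives $y_k^{\pm1}\varepsilon\in\hat A$ for $k$ outside the linked pair, and then $\pi^{\pm n}$ gives $(y_1y_2)^{\pm1}\varepsilon$. In case (a), we have
$$
g_{12}y_1\varepsilon=\pi s_{n-1}\cdots s_2\psi_1\varepsilon,\qquad
g_{21}y_2\varepsilon=\psi_1\pi s_{n-1}\cdots s_2\varepsilon .
$$
In case (b), $s_1\varepsilon=(\psi_1(x_2-x_1)-1)\varepsilon$ lies in $\hat A$. Hence so do $y_1^{\pm1}\varepsilon$, $y_2^{\pm1}\varepsilon$ and $g_{12}(y_1-y_2)\varepsilon=(\psi_1y_1-y_2\psi_1)\varepsilon$.

Now let $f\in\C[\cM(\beta)]$. As $f$ is central, $f\varepsilon'=(w\varepsilon)(f\varepsilon)(\varepsilon w^{-1})\in\hat A$ for all $\varepsilon'$. So the coefficients of $f$ in the basis $\psi_w$ are regular at all good points, and they lie in $P$. With Lemma \ref{Lem: basis}, this proves (1).

For (2), let $X\neq0$ be an $\hat A$-module killed by the maximal ideal of $\hat S$. The spaces $\varepsilon'X$ are isomorphic to each other. There are $n!$ of them except in case (b), where there are $n!/2$. In that case $x_1-x_2$ is nilpotent and $\psi_1x_2-x_1\psi_1=1$ on $\varepsilon X$, so $\dim\varepsilon X\ge2$.
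\end{proof}

For an $R(k)$-module $X$ and an $R(n-k)$-module $Y$, write $X\circ Y$ for the $R(n)$-module induced from $X\boxtimes Y$. Let $D$ be the set of shortest representatives of $\Sy_n/(\Sy_k\times\Sy_{n-k})$, so that $X\circ Y=\bigoplus_{w\in D}\psi_w(X\boxtimes Y)$. Since $\pi$ conjugates $R(n-1)\otimes R(1)$ to $R(1)\otimes R(n-1)$, we have
\begin{equation}\label{Eq: A1}
A_1=R(n)\pi R(n)=\sum_{j=1}^nR(n)\,\pi\psi_{n-1}\cdots\psi_j .
\end{equation}

\begin{lemma}\label{Lem: convolution}
Let $0\le k<n$. For an $A(k)$-module $X$ and an $R(n-k)$-module $Y$, the action of $R(n)$ on $X\circ Y$ extends functorially to $A(n)$ so that, for $u\in X\boxtimes Y$,
\begin{equation}\label{Eq: pi action}
\pi\psi_{n-1}\cdots\psi_j\,u=\begin{cases}\pi_X\psi_{k-1}\cdots\psi_j\,u&\text{if } j\le k,\\ 0&\text{if } j>k.\end{cases}
\end{equation}
Here $\pi_X$ is the action of $\pi\in A(k)$. The elements $W$ and $z_r$ act on $X\circ Y$ by the maps induced from their actions on $X$. For $k=n-1$, the functor is the tensor product with a bimodule which is $A(n)/A(n)\pi$ as a left module and is free of rank $n$ as a right $A(n-1)\otimes R(1)$-module.
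\end{lemma}
\begin{proof}
Let $\mathcal I=\sum_{l>k}\cK^+y_l$ and $\mathcal L=K[y_1,\dots,y_k]\rtimes(\Sy_k\times\Sy_{n-k})$. Then $\cK^+/\mathcal I$ is a $(\cK^+,\mathcal L)$-bimodule, with right basis $\psi_w$, $w\in D$. Define an embedding $\iota:A(k)\otimes R(n-k)\to\mathcal L$ by the substitution $y_p\mapsto y_p\prod_{l>k}g_{pl}$. It is the identity on $R(k)\otimes R(n-k)$. We have
$$
\pi\mathcal L\subset\mathcal I,\qquad \pi\psi_{n-1}\cdots\psi_k\equiv\iota(\pi)\pmod{\mathcal I}\quad(k\ge1).
$$
For the second relation, expand the $\psi$'s. The leading term is $\iota(\pi)$. The others lie in $\pi vK$ with $v\in\Sy_n$ and $v^{-1}(n)>k$, and this is contained in $\mathcal I$.

Let $\mathbf B=\bigoplus_{w\in D}\psi_w\,\iota(A(k)\otimes R(n-k))\subset\cK^+/\mathcal I$. It is stable under $R(n)$. By the two relations and \eqref{Eq: A1}, it is stable under $\pi$. Tensoring with $\mathbf B$ gives the action and \eqref{Eq: pi action}. The assertion on central elements follows from $W\equiv\iota(W)$ and $z_r\equiv\iota(z_r)$ modulo $\mathcal I$.

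The second relation also shows that the image of $A(n)$ in $\cK^+/\mathcal I$ is stable under right multiplication by $\iota(\pi)$, so it is all of $\mathbf B$. If $k=n-1$, then $\mathcal I=\cK^+\pi$, and $A(n)\cap\cK^+\pi=A(n)\pi$ by Lemma \ref{Lem: basis}.
\end{proof}

\begin{lemma}\label{Lem: finiteness}
Write $A=A(\beta)$ and $R=R(\beta)=A/A_{>0}$.
\begin{enumerate}
\item $A$ is finitely generated and projective over the polynomial ring $S[z_1,\dots,z_n]$.
\item $R$ has a resolution $0\to F_n\to\dots\to F_0=A\to R\to0$, where $F_k$ is a free $A$-module on $\binom nk$ generators of winding degree $k$.
\item Every finitely generated graded $A$-module has finite projective dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) and (2) by induction on $n$, for all $\beta$ at once. Put $\mathbf B=A/A\pi$.

(1) By Lemma \ref{Lem: convolution} and induction, $\mathbf B$ is finitely generated and projective over $S[z_1,\dots,z_{n-1}]$. So is $A/z_nA$, since it is filtered by the modules $A\pi^j/A\pi^{j+1}\simeq \mathbf B$. As $z_n$ is a non-zero-divisor of positive degree, the graded Nakayama lemma gives (1).

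(2) Apply the exact functor $-\circ R(1)$ to the resolution of $R(n-1)$. We get a resolution of $R$ whose $k$th term is a sum of $\binom{n-1}k$ copies of $\mathbf B$, generated in degree $k$. Replace each $\mathbf B$ by its resolution $A\xrightarrow{\,\cdot\pi\,}A$, and take iterated mapping cones.

(3) By (1), $A$ is noetherian. By (2) and the anti-automorphism, a high syzygy $X$ of the module satisfies $\operatorname{Tor}^A_{>0}(R,X)=0$. By (R1), after taking further syzygies, $R\otimes_AX$ is also projective over $R$. Then $X$ is projective by the graded Nakayama lemma.
\end{proof}

\begin{prop}\label{Prop: Azumaya}
$\oA(\beta)$ is an Azumaya algebra over $\C[\cM(\beta)]$.
\end{prop}
\begin{proof}
By Lemmas \ref{Lem: codim one}(1) and \ref{Lem: finiteness}(1), it is a finitely generated maximal Cohen--Macaulay module over this regular ring. So it is a vector bundle on $\cM(\beta)$. Its rank is that of $\cK$ over its center, which is $(n!)^2$. By Lemmas \ref{Lem: codim one}(2) and \ref{Lem: twisted}, its fibers are matrix algebras outside a subset of codimension at least two. Hence the determinant of $\oA\otimes\oA^{\rm op}\to\End(\oA)$ vanishes along no divisor, and so vanishes nowhere.
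\end{proof}

\begin{prop}\label{Prop: simples}
Every irreducible $A(\beta)$-module is of the form $X\circ Y$, where $\gamma\le\beta$, $X$ is an irreducible $\oA(\gamma)$-module and $Y$ is an irreducible $R(\beta-\gamma)$-module.
\end{prop}
\begin{proof}
All irreducible modules are finite dimensional by Lemma \ref{Lem: finiteness}(1). We first show that $X\circ Y$ is irreducible. Let $k=|\gamma|$, and assume $0<k<n$. Let $w_0$ be the longest element of $D$. Then $\pi^kw_0=y_1\cdots y_k$, while $\pi^kv\in\mathcal I$ for $v\in\Sy_n$ outside the coset of $w_0$.

Take a nonzero element $u=\sum_{w\in D}\psi_wu_w$ of a submodule. Choose $w$ of maximal length with $u_w\ne0$, and write $w_0=vw$, where the lengths add. The coset of $w_0$ does not occur in the expansion of $\psi_v\psi_{w'}$ for the other $w'$ with $u_{w'}\neq0$. Also $\pi^k\psi_v\psi_w\equiv\iota(\pi^k)$ modulo $\mathcal I$. Hence
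$$
\pi^k\psi_vu=\pi_X^ku_w\ne0 .
$$
So the submodule meets $X\boxtimes Y$. By \eqref{Eq: pi action}, the intersection is stable under $A(k)\otimes R(n-k)$, so it is all of $X\boxtimes Y$. This proves irreducibility.

Now let $L$ be an irreducible $A(n)$-module. If $\pi$ is invertible on $L$, take $X=L$. Otherwise $\Hom_A(A/A\pi,L)\ne0$. By Lemma \ref{Lem: convolution}, $L$ is then a quotient of $L'\circ Y''$ for irreducible modules $L'$ over $A(n-1)$ and $Y''$ over $R(1)$. By induction, $L'=X\circ Y'$. The isomorphism $(X\circ Y')\circ Y''\simeq X\circ(Y'\circ Y'')$ of $R(n)$-modules commutes with $\pi$, by \eqref{Eq: A1} and \eqref{Eq: pi action}. The composition factors of the latter module are the $X\circ Y$, where $Y$ is a composition factor of $Y'\circ Y''$.
\end{proof}

\section{Matrix factorizations}\label{Sec: MF}

Fix $\beta\ne0$, and write $A=A(\beta)$, $R=R(\beta)$. We give $A_d$ the {\it cohomological degree} $2d$. A {\it matrix factorization} is a finitely generated projective $A$-module $C$, graded by cohomological degree, with an $A$-linear map $d$ of degree one such that $d^2=W$. For two of them, $\Hom_A(C,C')$ is a complex under the graded commutator with $d$. Let $\cT$ be the resulting homotopy category, which is triangulated. The quotient $\overline C=R\otimes_AC$ is a bounded complex of projective $R$-modules, and $C\simeq A\otimes_R\overline C$ as a graded module.

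Let $(F_\bullet,d_0)$ be the resolution in Lemma \ref{Lem: finiteness}(2). A map $F_k\to F_{k+j}$ of winding degree less than $j$ is zero. Consequently, a null-homotopic map $F_\bullet\to F_{\bullet+j}$ of winding degree $j$ is zero. As $W$ kills $R$, there is $d_1:F_\bullet\to F_{\bullet+1}$ of winding degree one with $d_0d_1+d_1d_0=W$. The chain map $d_1^2$ is null-homotopic, so it is zero. For the same reason, right multiplication by an element of $R$ lifts uniquely to $F_\bullet$ in winding degree zero, and the lift commutes with $d_1$.

We obtain a matrix factorization $\bK=(\bigoplus F_k,\,d_0+d_1)$ with a right action of $R$, in which the generators of $F_k$ have cohomological degree $k$. Put
$$
\cE=\End_A(\bK),\qquad \Theta(C)=\Hom_A(C,\bK).
$$
The augmentation $\bK\to R$ induces a quasi-isomorphism
\begin{equation}\label{Eq: Theta}
\Theta(C)\longrightarrow\Hom_R(\overline C,R).
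\end{equation}
Indeed, the map is surjective, and its kernel is exact for $d_0$. The other parts of the differential do not lower the index $k$. So a cocycle in the kernel can be changed by coboundaries to remove its lowest component repeatedly, until it vanishes.

\begin{lemma}\label{Lem: E}
The cohomology of $\cE$ is $R^\Lambda(\beta)^{\rm op}$, concentrated in degree zero.
\end{lemma}
\begin{proof}
By \eqref{Eq: Theta}, it is the cohomology of $\Hom_R(\overline\bK,R)$, which lies in degrees $-n,\dots,0$. The last differential is, up to sign,
$$
\Hom_R(A_1,R)\to R,\qquad f\mapsto f(W).
$$
By Lemma \ref{Lem: finiteness}(2), $A_1$ is free of rank $n$, so the generators in \eqref{Eq: A1} form a basis. By Lemma \ref{Lem: W}, the image is $\sum_k\psi_{k-1}\cdots\psi_1x_1^\Lambda R$. This equals $Rx_1^\Lambda R$, because the elements $\psi_{k-1}\cdots\psi_1$ generate $R(n)$ as a right module over $R(1)\otimes R(n-1)$, which commutes with $x_1^\Lambda$. Thus $H^0(\cE)=R^\Lambda(\beta)^{\rm op}$.

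The ring $S$ acts on $H^*(\cE)$ through the finite dimensional algebra $H^0(\cE)$. So $\Hom_R(\overline\bK,R)$ is a complex of length $n$ of finitely generated free $S$-modules, with cohomology of finite length. As $S$ is regular of dimension $n$, the acyclicity lemma \cite[Lemme 1.8]{PS73} shows that it is exact in negative degrees.
\end{proof}

We may therefore identify the derived category of $\cE$ with that of right $R^\Lambda(\beta)$-modules.

\begin{thm}\label{Thm: MF}
The functor $\Theta$ is an equivalence from $\cT^{\rm op}$ to the bounded derived category of finite dimensional right $R^\Lambda(\beta)$-modules.
\end{thm}
\begin{proof}
By \eqref{Eq: Theta}, the cohomology of $\Theta(C)$ is finitely generated over $R$, hence finite dimensional. Consider the map
\begin{equation}\label{Eq: ff}
\Hom_\cT(C',C[j])\longrightarrow\Hom(\Theta C,\Theta C'[j]).
\end{equation}
It is bijective for $C=\bK$, hence for $C$ in the triangulated subcategory $\cT_0$ generated by $\bK$. So every bounded complex of finitely generated free modules is the image of an object of $\cT_0$.

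Let $\overline{C'}$ lie in degrees $\le b$. If the cohomology of $\Theta C$ lies in degrees $\le-N$, both sides of \eqref{Eq: ff} vanish for $j<N-b$. This is clear on the right. On the left, $\overline C$ is homotopy equivalent to a complex in degrees $\ge N$. The complex $\Hom_A(C',C)$ has a filtration, finite in each degree, with quotients $\Hom_R(\overline{C'},A_d\otimes_R\overline C)$, and these have no cohomology below degree $N-b+2d$.

For arbitrary $C$ and $N$, a truncated free resolution of $\Theta C$ gives a triangle $C_2\to C\to C_1$, where $C_1\in\cT_0$ and the cohomology of $\Theta C_2$ lies in degrees $\le-N$. Letting $N$ grow, we see that \eqref{Eq: ff} is bijective.

It remains to show that every module $M$ is in the image. Choose $j\ge1$ at least the global dimension of $R$, and $N>j$. Truncating a free resolution of $M$, we find $C\in\cT_0$ such that the complex $U=\Hom_R(\overline C,R)$ has $H^0(U)=M$ and no other cohomology outside degree $-N$. The cokernel of $U^{-j-1}\to U^{-j}$ is a $j$th syzygy of $M$ over $R$, so it is projective. Hence $U$ splits in degree $-j$.

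Dually, $\overline C=\overline C_-\oplus\overline C_+$, where the summands lie in degrees $\le j$ and $\ge j$, and the dual of $\overline C_-$ has cohomology $M$ only. The components of $d$ of positive winding degree send generators of degree $\le j$ to multiples of generators of degree $<j$. So $C_-=A\otimes_R\overline C_-$ is stable under $d$, and $\Theta(C_-)\simeq M$.
\end{proof}

\section{Complexity of $R^\Lambda(\beta)$}\label{Sec: main}

We keep the notation of the previous section. Let $\cO$ be the center of $A$. It is finite over $S[z_1,\dots,z_n]$, and $\cO[z_n^{-1}]=\C[\cM(\beta)]$ by Proposition \ref{Prop: Azumaya}. For $C\in\cT$, the cohomology $H^*\End_A(C)$ is a finitely generated graded $\cO$-module. Let $\supp C\subset\Spec\cO$ be its support. It consists of the primes $\p$ such that $C_\p$, regarded as $\Z/2$-graded, is not contractible.

By Theorem \ref{Thm: MF}, the graded components of $H^*\End_A(C)$ are finite dimensional. Hence $\supp C$ lies over a finite subset of $\Spec S$, and its dimension is the rate of growth of these components. As $R^\Lambda(\beta)$ is isomorphic to its opposite, we obtain
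\begin{equation}\label{Eq: cx}
\cx R^\Lambda(\beta)=\max\bigl(\{0\}\cup\{\dim\supp C\mid 0\neq C\in\cT\}\bigr).
\end{equation}

\begin{prop}\label{Prop: upper}
We have $\cx R^\Lambda(\beta)\le\dim\cN^\Lambda_{\le\beta}$.
\end{prop}
\begin{proof}
Let $\mathfrak m$ be a closed point of $\supp C$. The completion $\hat A$ of $A$ at $\mathfrak m$ is semiperfect. Let $J$ be its radical. If a component of $d$ between indecomposable summands of $\hat C$ is invertible, we can split off a contractible factorization. As $\hat C$ is not contractible, we reach a nonzero factorization $C'$ with $dC'\subset JC'$. Then $WC'\subset J^2C'$.

Let $L$ be an irreducible quotient of the module $C'$. A self-extension of $L$ is killed by $J^2$, and it is either split or a quotient of $C'$. So $W$ acts as zero on every self-extension of $L$.

Write $L=X\circ Y$ as in Proposition \ref{Prop: simples}, and let $u\in\cM(\gamma)$ be the central character of $X$. Suppose that $dW$ is nonzero on some tangent vector at $u$. By Proposition \ref{Prop: Azumaya}, the pullback of $\oA(\gamma)$ along this vector is a matrix algebra over the dual numbers. Its column module $\widetilde X$ is a self-extension of $X$ on which $W\ne0$. By Lemma \ref{Lem: convolution}, $\widetilde X\circ Y$ is a self-extension of $L$ on which $W\ne0$, a contradiction. Hence $u\in\cN^\Lambda_\gamma$ by Proposition \ref{Prop: critical}.

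By Lemma \ref{Lem: convolution} again, the value of $z_r$ at $\mathfrak m$ is $z_r(u)$. Thus the finite map $\Spec\cO\to\Spec S\times\C^n$ sends $\supp C$ into the product of a finite set with the union of the images of the $\cN^\Lambda_\gamma$, $\gamma\le\beta$. Now apply \eqref{Eq: cx}.
\end{proof}

\begin{prop}\label{Prop: lower}
If $\cN^\Lambda_\beta$ is not empty, then $\cx R^\Lambda(\beta)\ge\dim\cN^\Lambda_\beta$.
\end{prop}
\begin{proof}
Let $\p\subset\cO$ be the prime ideal of an irreducible component of $\cN^\Lambda_\beta$. This variety is the critical locus of $W$, which has winding degree one. So $\p$ is homogeneous, and $W\in\p$ by Euler's identity. Both $W$ and $dW$ vanish on the component, so $W\in\p^2\cO_\p$. The local ring $\cO_\p$ is regular and $W\ne0$. Hence $\cO_\p/(W)$ is not regular.

The graded module $X=A/\p A$ is killed by $W$ and has finite projective dimension over $A$, by Lemma \ref{Lem: finiteness}(3). As $W$ is a non-zero-divisor, a high syzygy $X'$ of $X$ over $A/WA$ has projective dimension at most one over $A$. Take a graded projective resolution $0\to C^{\rm odd}\to C^{\rm even}\to X'\to0$. Multiplication by $W$ on $C^{\rm even}$ factors through $C^{\rm odd}$, and this defines a matrix factorization $C$.

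Suppose that $C_\p$ is contractible. Then $X'_\p$ is projective over $A_\p/WA_\p$, which is free over $\cO_\p/(W)$ by Proposition \ref{Prop: Azumaya}. So $X_\p$ has finite projective dimension over $\cO_\p/(W)$. But $X_\p$ is a nonzero sum of copies of the residue field, so this ring would be regular. Hence $\p\in\supp C$, and we apply \eqref{Eq: cx}.
\end{proof}

We now put the pieces together. By (R3), we may assume that $\Lambda-\beta$ is dominant, and the case $\beta=0$ is trivial. Proposition \ref{Prop: lower} and Lemma \ref{Lem: monotone} give
$$
\dim\cN^\Lambda_\gamma\le\cx R^\Lambda(\gamma)\le\cx R^\Lambda(\beta)
$$
for every nonempty stratum of $\cN^\Lambda_{\le\beta}$. Proposition \ref{Prop: upper} is the opposite inequality. This proves the main theorem.

\begin{thm}\label{Thm: main}
Let the Cartan matrix be of finite type, and let the ground field be $\C$. Let $\Lambda-\beta$ be a weight of $V(\Lambda)$, and let $\Lambda-\beta^+$ be the dominant weight in its Weyl group orbit. Then
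$$
\cx R^\Lambda(\beta)=\dim\cN^\Lambda_{\le\beta^+}.
$$
\end{thm}

Put $c(\Lambda)=\max_\beta\cx R^\Lambda(\beta)$. By the theorem and Lemma \ref{Lem: N}, it equals $\dim\cN^\Lambda$, and it is attained at the smallest dominant weight of $V(\Lambda)$.

\begin{cor}\label{Cor: main}
\begin{enumerate}
\item $\cx R^\Lambda(\beta)$ is at most the length of the longest chain of dominant weights from $\Lambda$ to $\Lambda-\beta^+$.
\item In the simply laced types, for $0\le s\le k$,
$$
\sum_{\alpha\in\Delta_+}\min(s\hgt\alpha,\,k-s)\le c(k\rho)\le k|\Delta_+| .
$$
\item In the simply laced types, for $\omega$ minuscule and $k\geq1$, $c(k\omega)$ is the dimension of the space of $(k-1)$-jets of $\Spec H^*(G/P_\omega,\C)$. In particular, $c(2\omega)$ is the minimal number of generators of this cohomology ring.
\item In type $C_\ell^{(1)}$, let $i$ be even with $2\le i\le\ell$, and let
$$\beta=\tfrac i2\alpha_0+(i-1)\alpha_1+(i-2)\alpha_2+\dots+\alpha_{i-1},$$
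which is $\frac i2\delta-\varpi_i$ in the notation of \cite{AP16}. Then $\cx R^{\Lambda_0}(\beta)=i/2$.
\item If $\dim\cN^\Lambda_{\le\beta^+}\ge3$, then $R^\Lambda(\beta)$ is wild.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1)--(3) follow from Proposition \ref{Prop: examples}. In (4), the algebra depends only on the support of $\beta$, which is a diagram of type $C_i$. There $\Lambda_0$ restricts to the fundamental weight of the long root and $\Lambda_0-\beta$ restricts to zero. So Proposition \ref{Prop: examples}(4) applies.

For (5), note that $\cE$ is a dg algebra over $\cO$. This gives a graded homomorphism from $\cO$ to the Hochschild cohomology of $\cE$, which is that of $R^\Lambda(\beta)$. By Theorem \ref{Thm: MF}, all $\operatorname{Ext}^*(M,M')$ are finitely generated over its image. The algebra $R^\Lambda(\beta)$ is symmetric \cite[Prop.\ 3.10]{SVV17}. A self-injective algebra with this finiteness property and complexity at least three is wild by \cite[Thm.\ 4.1]{BS10}.
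\end{proof}

\end{document}
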